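\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{hypothesis}[prop]{Hypothesis}
\newtheorem{remark}[prop]{Remark}

\newcommand{\cala}{\mathcal{A}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calx}{\mathcal{X}}
\newcommand{\sminus}{\smallsetminus}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\numberwithin{equation}{section}

\begin{document}
\title[Finitely presented sharply $2$-transitive groups]
{Finitely presented sharply $2$-transitive groups and the word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a finitely generated group has solvable word problem if and only if it embeds in a finitely presented sharply $2$-transitive group with finitely generated point stabilizers. This is a strong form of the Boone--Higman conjecture. The overgroups we construct have no non-trivial abelian normal subgroup, and their point stabilizers are free of rank $5$.
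\end{abstract}

\maketitle

\section{Introduction}

By work of Zassenhaus \cite{Z}, a finite sharply $2$-transitive group is the affine group of a near-field. Rips, Segev and Tent \cite{RST} showed that no such description holds in general: every group embeds in a sharply $2$-transitive group which is \emph{non-split}, that is, has no non-trivial abelian normal subgroup. Their examples have characteristic $2$. Examples in characteristic $0$ and in large odd characteristic followed \cite{RT,AAT}, and Andr\'e and Guirardel \cite{AG} found finitely generated simple ones. See \cite{T} for a survey.

These constructions meet infinitely many requirements, one after another. It is natural to ask how much of their freedom remains if the group \emph{and its action} must be given by finitely many data, namely a finite presentation and a finite generating set for a point stabilizer. Virtually free groups can act sharply $2$-transitively on infinite sets \cite{NS}, but the stabilizers are then infinitely generated. We know of no earlier infinite example given by finite data in this sense.

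We prove that the word problem is the only obstruction to embedding a group in such an example. This connects the subject with the conjecture of Boone and Higman \cite{BH} that every finitely generated group with solvable word problem embeds in a finitely presented simple group. Background on that conjecture is collected in Appendix \ref{app}.

A subgroup $A$ of $B$ is \emph{malnormal} if $A\cap gAg^{-1}=1$ whenever $g\in B\sminus A$. A countable group has solvable word problem if it does so with respect to some finite or infinite sequence of generators.

\begin{thm}\label{thm main}
Let $Q$ be a countable group with solvable word problem. There are a finitely presented group $B$ containing $Q$ and an infinite dihedral group, an injective endomorphism $\varphi$ of $B$, an involution $t\in B$ and a subgroup $A\le B$ such that, with $t_n=\varphi^n(t)$,
\begin{itemize}
\item[(a)] $A=A_1*\varphi(A_1)*\varphi^2(A_1)*\cdots$, where $A_1$ is free of rank $4$, and $\varphi^{-1}(A)=A$;
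\item[(b)] $A$ is malnormal in $B$, and $A, At_0A, At_1A,\dots$ are pairwise distinct;
\item[(c)] for every $g\in B\sminus A$ there is an $n$ with $\varphi(g)\in At_nA$.
\end{itemize}
\end{thm}

\begin{remark}
Starting from a group $C$, we perform infinitely many of the extensions of \cite{RST} at once (\S\ref{sect completion}). We then embed the result malnormally in a finitely presented group (\S\ref{sect fp}). Kleene's recursion theorem allows us to arrange that this last group is $C$ itself, and $\varphi$ is the resulting embedding. The main work is to show that the self-reference is harmless. This rests on a length estimate (\S\ref{sect self}).
\end{remark}

Passing to the ascending HNN extension defined by $\varphi$ gives our main result.

\begin{thm}\label{thm s2t}
Every countable group with solvable word problem embeds in a group $\calg$ with a subgroup $\cala$ such that
\begin{enumerate}
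\item $\calg$ is finitely presented and $\cala$ is free of rank $5$;
\item $\calg$ acts sharply $2$-transitively on the cosets of $\cala$;
\item no involution of $\calg$ fixes a point;
\item $\calg$ has no non-trivial abelian normal subgroup.
\end{enumerate}
\end{thm}

This yields the following characterization.

\begin{thm}\label{thm iff}
A finitely generated group has solvable word problem if and only if it embeds in a finitely presented sharply $2$-transitive group with finitely generated point stabilizers.
\end{thm}
\begin{proof}
One direction is Theorem \ref{thm s2t}. Conversely, let $\calg$ be such a permutation group, let $\cala$ be a point stabilizer and let $h\notin\cala$. An element $g$ is non-trivial exactly when $g$ or $h^{-1}gh$ lies in $\calg\sminus\cala=\cala h\cala$. So the non-trivial words, as well as the trivial ones, can be enumerated.
\end{proof}

Together with the theorem of Belk and Zaremsky stated in Appendix \ref{app}, it gives the following.

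\begin{cor}\label{cor BH}
Every finitely generated group with solvable word problem embeds in a finitely presented simple group.
\end{cor}

Embedding problems of this kind have moved quickly in 2026 (see for instance \cite{O}), and we claim no priority for Corollary \ref{cor BH}. Theorem \ref{thm s2t} concerns characteristic $2$ only. We do not know whether it has an analogue in characteristic $0$, and it does not bear on the splitting problem in small odd characteristic.

Several ingredients are adapted from earlier work. The two kinds of extension in \S\ref{sect completion} are those of \cite{RST}. The reduction of the number of generators goes back to \cite{HNN}, and the use of doubles to Higman \cite{H}. Malnormal embeddings in finitely presented groups were obtained, by a different method, by Wagner \cite{W}. Ascending HNN extensions over a self-embedding of a finitely presented group appear in \cite{BDM}, and the recursion theorem is used in a similar spirit for tilings in \cite{DRS}. The one deep result used in the proof of Theorem \ref{thm main} is an embedding theorem of Olshanskii and Sapir, quoted in the proof of Lemma \ref{lem K}.

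\section{Preliminaries on amalgams and free groups}\label{sect prelim}

Let $Z$ and $M_i$ be groups, and let $L_i$ be a common subgroup of $Z$ and $M_i$. Amalgamating each $M_i$ with $Z$ along $L_i$ gives the \emph{star} with \emph{center} $Z$, \emph{leaves} $M_i$ and \emph{edge groups} $L_i$. An expression
\[
z_0m_1z_1\cdots m_kz_k,\qquad z_j\in Z,\quad m_j\in M_{i_j}\sminus L_{i_j},
\]
is \emph{reduced} if $z_j\notin L_{i_j}$ whenever $0<j<k$ and $i_j=i_{j+1}$. The $z_j$ are its \emph{central syllables}. We use Britton's lemma and the following standard facts freely (see \cite[Chapter IV]{LS}).
\begin{itemize}
\item[(S1)] Two reduced expressions of one element have the same $k$ and the same sequence of leaves. If $k\ge1$, then $z_0=z_0'l$ and $lm_1=m_1'l'$ for some $l,l'\in L_{i_1}$.
\item[(S2)] If $L_i\le Z_0\le Z$ and $L_i\le N_i\le M_i$ for all $i$, then $Z_0$ and the $N_i$ generate the star with center $Z_0$ and leaves $N_i$. A reduced expression lies in this subgroup exactly when all $z_j\in Z_0$ and all $m_j\in N_{i_j}$.
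\end{itemize}
Call a subgroup \emph{decidable} if its membership problem is solvable. Suppose that the center and leaves have solvable word problem, that the edge groups are decidable on both sides, and that the identifications are computable. Then reduced expressions can be computed. So the star has solvable word problem, and its center is decidable.

\begin{lemma}\label{lem cut}
Consider words whose letters lie in the center or the leaves of a star. Call a word \emph{central} if it can be cut into pieces, each of which is a letter from $Z$ or has its value in an edge group. Let $g$ be the value of a word $w$.
\begin{enumerate}
\item $g$ has a reduced expression whose central syllables are values of (possibly empty) central subwords of $w$.
\item If $g$ has finite order and is not conjugate into a leaf, then some cyclic permutation of $w$ is central.
\end{enumerate}
\end{lemma}
\begin{proof}
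(1): Cut $w$ into as few pieces as possible, each a letter from $Z$ or a subword with value in a leaf. Let the $m_j$ be the values of those pieces which do not lie in $Z$. If the resulting expression were not reduced, we could merge pieces.

(2): Minimize also over cyclic permutations. If some piece lies outside $Z$, then a conjugate of $g$ has the form $m_1z_1\cdots m_kz_k$. By minimality all powers of this expression are reduced, unless $k=1$ and $z_1\in L_{i_1}$. Both alternatives contradict the assumption on $g$.
\end{proof}

In the free group $F=F(x,y)$ put
\[
u_s=u_s(x,y)=y\,x^sy^2x^sy^3x^sy^4x^sy^5x^sy^6\qquad(s\ge1).
\]

\begin{lemma}\label{lem words}
Let $\Sigma$ be a set of positive integers, let $L=\lan u_s\mid s\in\Sigma\ran$, and let $l=u_{s_1}^{\pm1}\cdots u_{s_k}^{\pm1}$ be a reduced word in these generators.
\begin{enumerate}
\item In $F$, the element $l$ has length at least $s_1+\dots+s_k$ and has at least $k$ syllables. So the $u_s$ are a basis of $L$, and $L$ is decidable if $\Sigma$ is.
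\item Suppose that $lm\in m'L$, where $m\in F$ and $m'\in F\sminus L$. Put $\mu=|m|+|m'|$. Then $k\le2\mu$ and all $s_j\le\mu$. In particular $L$ is malnormal in $F$.
\end{enumerate}
\end{lemma}
\begin{proof}
The part $(y^2x^sy^3x^sy^4x^sy^5)^{\pm1}$ of each factor survives free reduction. This gives (1).

The syllable $y^{\pm3}$ occurs once in each factor and nowhere else. So the subword $(xy^3x^sy)^{\pm1}$ marks a definite position in a factor $u_s^{\pm1}$. If the bounds in (2) fail, some such marker in $l$ has more than $\mu$ letters on each side. It survives in $l'=m'^{-1}lm\in L$ and is a marker there. Hence $m'^{-1}l_1=l_1'$, where $l_1,l_1'\in L$ are the products of the factors preceding the marked ones. This contradicts $m'\notin L$. Finally, $L\cap mLm^{-1}$ is finite for $m\notin L$, so it is trivial.
\end{proof}

\begin{lemma}\label{lem K}
Let $U_0,U_1,\dots$ be countable groups with uniformly solvable word problem. There are a finitely presented group $K$ with solvable word problem and uniformly computable embeddings $U_i\to K$ with uniformly decidable images.
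\end{lemma}
\begin{proof}
Let $U$ be the free product of the $U_i$, with generators $g_1,g_2,\dots$. Amalgamate $U*F(a,b)$ with $F(a',b')$ by setting $g_ju_j(a,b)=u_j(a',b')$. The retraction onto $F(a,b)$ is injective on the edge group, so the edge group is decidable on both sides by Lemma \ref{lem words}. Thus the amalgam $U'$ has four generators and solvable word problem, and the $U_i$ are uniformly decidable in it.

Olshanskii and Sapir \cite{OS}, refining Clapham \cite{C}, proved that \emph{every finitely generated group with solvable word problem embeds quasi-isometrically in a finitely presented group with solvable word problem}. Let $K$ be such a group for $U'$. A word lies in $U'$ only if it equals a word in the generators of $U'$ of linearly bounded length. So $U'$ is decidable in $K$.
\end{proof}

\section{The completion step}\label{sect completion}

In this section we merge prescribed double cosets while adding only four generators to a malnormal subgroup.

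Let $C$ be a group and $t_0,t_1,\ldots\in C$. Let $\Sigma=\Sigma'\sqcup\Sigma''$ be a set of positive integers, and for $s\in\Sigma$ let $v_s\in C$ and $n(s)\ge0$. Assume that $v_s$ and $t_{n(s)}$ have the same order if $s\in\Sigma''$. Form the HNN extension
\[
C_1=\lan C,\ f_s\ (s\in\Sigma)\mid f_s^{-1}t_{n(s)}f_s=v_s\ (s\in\Sigma'')\ran,
\]
and put $f_s'=t_{n(s)}f_sv_s^{-1}$. Thus $f_s'=f_s$ for $s\in\Sigma''$. The homomorphism $\pi\colon C_1\to F$ which kills $C$ and sends $f_s$ to $u_s$ shows that
\[
L_1=\lan f_s\mid s\in\Sigma\ran\quad\text{and}\quad L_2=\lan f'_s\mid s\in\Sigma'\ran
\]
are free on the indicated generators. Let $C_2$ be the star with center $C_1$ and leaves $F_i=F(x_i,y_i)$, $i=1,2$, in which
\[
f_s=u_s(x_1,y_1)\quad(s\in\Sigma),\qquad f_s'=u_s(x_2,y_2)\quad(s\in\Sigma').
\]
We extend $\pi$ to $C_2$ by $x_i\mapsto x$ and $y_i\mapsto y$.

For the rest of this section, assume that the $t_n$ are involutions and that $H\le C$ contains none of the elements $t_n,v_s$. Put
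\[
H_1=\lan H,L_1,L_2\ran,\qquad H_2=\lan H,F_1,F_2\ran.
\]

\begin{thm}\label{thm completion}
\begin{enumerate}
\item $H_2=H*F_1*F_2$, $H_2\cap C_1=H_1$ and $H_1\cap C=H$. Moreover $v_s\in H_2t_{n(s)}H_2$ for all $s\in\Sigma$.
\item Suppose that $H$ is torsion-free and malnormal in $C$, and that the elements $t_n$ $(n\ge0)$, $v_s$ $(s\in\Sigma)$ and $v_s^{-1}$ $(s\in\Sigma')$ lie in pairwise distinct double cosets of $H$. Then $H_2$ is malnormal in $C_2$, and the double cosets $H_2t_nH_2$ are pairwise distinct.
\end{enumerate}
\end{thm}

We need some notation. For a stable letter $\theta=f_s$ put $(\theta^-,\theta^+)=(t_{n(s)},v_s)$, and for $\theta=f_s^{-1}$ put $(\theta^-,\theta^+)=(v_s,t_{n(s)})$. A subword $\theta c\theta^{-1}$ with $c\in C$ is a \emph{pinch} if $c=1$, or if $s\in\Sigma''$ and $c=\theta^+$. An expression $c_0\theta_1c_1\cdots\theta_kc_k$ without pinches is \emph{reduced}, and the $c_j$ are its central syllables.

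The two \emph{frames} of $\theta$ are the pairs $(1,1)$ and $(\theta^-,\theta^+)$. For a frame $(\xi,\eta)$, the element $\xi\theta\eta^{-1}$ is $f_s^{\pm1}$ or $f_s'^{\pm1}$. Given a reduced expression and frames $(\xi_j,\eta_j)$ of its letters $\theta_j$, we call the elements
\[
\eta_jc_j\xi_{j+1}^{-1}\qquad(0\le j\le k,\ \ \eta_0=\xi_{k+1}=1)
\]
the \emph{residues}.

\begin{lemma}\label{lem fold}
Every $\alpha\in H_1$ can be written as
\begin{equation}\label{eq alpha}
\alpha=h_0(\xi_1\theta_1\eta_1^{-1})h_1\cdots(\xi_k\theta_k\eta_k^{-1})h_k
\end{equation}
with $h_j\in H$, with frames $(\xi_j,\eta_j)$, and without pinches. We have $H_1=H*L_1*L_2$ and $H_1\cap C=H$. A reduced expression lies in $H_1$ if and only if, for some choice of frames, all its residues lie in $H$.
\end{lemma}
\begin{proof}
Write an element of the abstract free product $H*L_1*L_2$ in the form \eqref{eq alpha} with $k$ minimal, using the frame $(1,1)$ whenever $s\in\Sigma''$. Suppose that $\theta_j\eta_j^{-1}h_j\xi_{j+1}\theta_{j+1}$ is a pinch. Both $\eta_j$ and $\xi_{j+1}$ lie in $\{1,\theta_j^+\}$, and $\theta_j^+\notin H$. Hence $h_j=1$ and $\eta_j=\xi_{j+1}$. So two consecutive generators cancel, contrary to minimality. Britton's lemma now gives the first two assertions.

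Two reduced expressions of one element differ by replacing some letters $\theta$ with $s\in\Sigma''$ by $\theta^-\theta(\theta^+)^{-1}$. This amounts to a change of frames, and the last assertion follows.
\end{proof}

Call $g\in C_2$ \emph{$2$-trim} if it has a reduced expression $z_0m_1\cdots m_kz_k$ with $k\ge0$ and $z_0,z_k\notin H_1$. Call $g\in C_1$ \emph{$1$-trim} if it has a reduced expression $c_0\theta_1\cdots\theta_kc_k$ with $k\ge1$ and
\[
c_0\notin H\cup H\theta_1^-,\qquad c_k\notin H\cup(\theta_k^+)^{-1}H .
\]

\begin{remark}\label{rem trim}
An element $g\in C_2\sminus H_2$ can be \emph{trimmed} inside $H_2gH_2$ as follows. In a reduced expression, delete everything before the first and after the last central syllable outside $H_1$. The result is $2$-trim. If it is a single central syllable, take a reduced expression $c_0\theta_1\cdots\theta_kc_k$ for it. If $c_0\in H\xi$ for a frame $(\xi,\eta)$ of $\theta_1$, pass to $\eta c_1\theta_2\cdots\theta_kc_k$. Do the same at the right end, and repeat. We finish with a $1$-trim element or with one of the residues.
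\end{remark}

In the next lemma, primes refer to the chosen expression for $g'$.

\begin{lemma}\label{lem trim}
\begin{enumerate}
\item Let $g,g'$ be $2$-trim and $\alpha g=g'\alpha'$ with $\alpha,\alpha'\in H_2$. Then $\alpha,\alpha'\in H_1$ and $k=k'$. If $k\ge1$, then $m_1,m_1'$ lie in the same leaf $F_i$, and $\alpha=z_0'lz_0^{-1}$ for some $l\in L_i$ with $lm_1\in m_1'L_i$.
\item Let $g$ be $1$-trim. Then $g\notin H_1CH_1$. If $g'$ is also $1$-trim and $\alpha g=g'\alpha'$ with $\alpha,\alpha'\in H_1$, then $\alpha=c_0'wc_0^{-1}$, where $w\in\{1,\theta_1^-\}$ and $w^2=1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1): By (S2), the central syllables of $\alpha$ and $\alpha'$ lie in $H_1$, which contains the edge groups. So the concatenations $\alpha g$ and $g'\alpha'$ are reduced. The first central syllable of $g'\alpha'$ is not in $H_1$. By (S1) the same holds for $\alpha g$, which forces $\alpha\in H_1$. By symmetry $\alpha'\in H_1$. The rest is (S1).

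(2): Write $\alpha$ and $\alpha'$ as in \eqref{eq alpha}. The conditions on the end syllables prevent pinches in $\alpha g\alpha'$ and in $g'\alpha'$. In particular $\alpha g\alpha'\notin C$. If $\alpha$ had a first stable letter $\theta$, then comparing $\alpha g$ with $g'\alpha'$ would give $\theta=\theta_1'$ and $c_0'\in H\cup H\theta^-$. So $\alpha\in H$, and the same comparison gives $\alpha c_0=c_0'w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm completion}]
Part (1) follows from Lemma \ref{lem fold}, (S2), and the equation $v_s=f_s'^{-1}t_{n(s)}f_s$.

For (2), consider the graph whose vertices are the double cosets of $H$ in $C$, with an edge $(s,\epsilon)$ joining $Ht_{n(s)}H$ to $Hv_s^{\epsilon}H$ for each $s\in\Sigma$ and $\epsilon=\pm1$. For $s\in\Sigma''$ we identify $(s,1)$ with $(s,-1)$. By assumption this graph is a forest in which the vertices $Ht_nH$ lie in different components.

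Let $g,g'\in C\sminus H$ and $\alpha g=g'\alpha'$ with $\alpha,\alpha'\in H_2$. By Lemma \ref{lem trim}(1), $\alpha,\alpha'\in H_1$. Write them as in \eqref{eq alpha}, with primes for $\alpha'$. They have the same stable letters $\theta_1,\dots,\theta_k$. After changing frames at letters with $s\in\Sigma''$, we may assume that $\alpha g$ and $g'\alpha'$ have the same central syllables. Put $p_j=\xi_j\xi_j'^{-1}$ and $q_j=\eta_j\eta_j'^{-1}$ for $1\le j\le k$, and put $q_0=g'$ and $p_{k+1}=g$. Equality of the central syllables says that
\begin{equation}\label{eq walk}
q_j=h_jp_{j+1}h_j'^{-1}\qquad(0\le j\le k).
\end{equation}
As $q_0\notin H$, induction on $j$ shows that $\alpha$ and $\alpha'$ use different frames at each $\theta_j$. Thus $p_j=(\theta_j^-)^{\epsilon_j}$ and $q_j=(\theta_j^+)^{\epsilon_j}$, where $\epsilon_j=1$ if $\alpha$ has the non-trivial frame and $\epsilon_j=-1$ otherwise. So \eqref{eq walk} describes a walk of length $k$ from $Hg'H$ to $HgH$.

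Suppose that the walk backtracks after step $j$. Then $\theta_{j+1}=\theta_j^{-1}$, and either $\epsilon_j=\epsilon_{j+1}$ or the index of $\theta_j$ is in $\Sigma''$. In both cases $q_j=p_{j+1}\notin H$, so $h_j=1$ by malnormality. Then \eqref{eq alpha} has a pinch, a contradiction.

It follows that the $H_2t_nH_2$ are distinct. It also follows that if $g=g'$, then $k=0$, so that $\alpha=1$.

It remains to show that $\alpha g=g\alpha'$ implies $\alpha=1$ for arbitrary $g\in C_2\sminus H_2$. We may trim $g$, and the case $g\in C$ has just been treated. If $g$ is $2$-trim with $k\ge1$, apply Lemmas \ref{lem trim}(1) and \ref{lem words}(2). If $g$ is $1$-trim, then Lemma \ref{lem trim} gives $\alpha^2=1$, and $H_2$ is torsion-free by (1).
\end{proof}

\section{The finite presentation step}\label{sect fp}

Here we attach a finitely presented group to each enumeration of relators. It is important that the generating set does not depend on the enumeration, and that a certain quotient always has solvable word problem.

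Fix a standard numbering $\Omega_0,\Omega_1,\dots$ of the recursively enumerable sets of \emph{items}, an item being a finite tuple of words and numbers whose last entry is a number. We enumerate each $\Omega_e$ in stages, computably in $e$ and without repetition. By delaying, we arrange that at most one item appears at each stage, and that an item with last entry $\beta$ appears at a stage greater than $\beta$.

Let $D=\{a,b,a',b'\}$, and let $\rho$ be the map to $F(a,b)$ which deletes primes. A \emph{relator item} is a pair $(r,\beta)$, where $r$ is a non-empty word in $D^{\pm1}$ with $\rho(r)=1$. Fix $e$. If a relator item enters $\Omega_e$ at stage $T$, denote its word by $r_T$. Put
\[
\Gamma_e=\lan D\mid\text{all }r_T\ran .
\]
Below, $\Gamma$ stands for either $\Gamma_e$ or its quotient $F(a,b)$.

Let $S$ be a copy of $F$. For $r_T=d_1\cdots d_m$ with $d_i\in D^{\pm1}$, put $\sigma_{T,i}=u_{2^T3^i}\in S$ for $0\le i<m$ and $\sigma_{T,m}=\sigma_{T,0}$. In $\Gamma*S$ define
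\[
\omega_{T,i}=\sigma_{T,i-1}\,d_i\,\sigma_{T,i}^{-1}\qquad(1\le i\le m).
\]
Let $Y$ be the subgroup generated by all the $\omega_{T,i}$. For $d\in D$, the subgroup $L_d=\lan d\ran*S$ is free of rank $3$. Let $Y_d\le L_d$ be generated by those $\omega_{T,i}$ with $d_i=d^{\pm1}$.

\begin{lemma}\label{lem Y}
\begin{enumerate}
\item The retraction $\Gamma*S\to S$ is injective on $Y$. So $\rho$ identifies the groups $Y$ obtained from the two choices of $\Gamma$.
\item If $g$ is a product of elements $\omega_{T,i}^{\pm1}$ with $|r_T|\le n$, then every $\Gamma$-syllable of $g$ has length at most $n$ in the generators $D$.
\item $Y$ and the $Y_d$ are decidable in $F(a,b)*S$, uniformly in $e$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\tau_{T,i}=\sigma_{T,i}(d_1\cdots d_i)^{-1}$. Since $r_T=1$ in $\Gamma$, we have $\tau_{T,m}=\tau_{T,0}$. Also $\omega_{T,i}=\tau_{T,i-1}\tau_{T,i}^{-1}$. The $\tau_{T,i}$ with $i<m$ retract to distinct members of a free family, which gives (1).

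After free reduction in the $\tau$'s, the element $g$ in (2) is a product of blocks $\tau_{T,i}\tau_{T,j}^{-1}$. Each $\Gamma$-syllable therefore has the form $(d_1\cdots d_i)^{-1}(d_1\cdots d_j)$. This gives (2).

For (3), write the image of a given element in $S$ in terms of the $\sigma$'s, if this is possible. Only finitely many $T$ occur. By freeness, the element lies in $Y$, or in $Y_d$, exactly when it is a product of generators of that subgroup with these values of $T$. This is a membership problem for a finitely generated subgroup of a free group.
\end{proof}

Let $E_d$ be a second copy of $L_d$, and let $J_d=L_d*_{Y_d}E_d$ be the double. Let $W$ be the star with center $Y$, leaves $E_d$ and edge groups $Y_d$ $(d\in D)$. It is generated by the $E_d$. By Lemma \ref{lem Y}(3), these groups have solvable word problem uniformly in $e$.

Apply Lemma \ref{lem K}, once and for all, to $Q$, to an infinite dihedral group, and to the groups $J_d$ and $W$ for \emph{all} $e$. Take five copies $K_d$ $(d\in D)$ and $K_0$ of the resulting group $K$. Let $\calx$ be the disjoint union of their finite generating sets, and fix a word $t$ representing an involution of $K_0$.

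For our fixed $e$, regard $J_d$ as a subgroup of $K_d$, and $W$ as a subgroup of $K_0$. Let $\Gamma'$ be the star with center $\Gamma*S$, leaves $K_d$ and edge groups $L_d$. By (S2), the subgroup $\Delta$ generated by $\Gamma*S$ and the $J_d$ is the star with leaves $J_d$. Equivalently, $\Delta$ is the star with center $\Gamma*S$, leaves $E_d$ and edge groups $Y_d$. By (S2) again, the $E_d$ generate a copy of $W$ in $\Gamma'$. So we can form
\[
\Gamma''=\Gamma'*_WK_0 .
\]
Write $B_e$ for $\Gamma''$ when $\Gamma=\Gamma_e$, and $\bar B_e$ when $\Gamma=F(a,b)$. The map $\rho$ extends to a homomorphism $\rho\colon B_e\to\bar B_e$ which is injective on each copy of $K$.

\begin{thm}\label{thm fp}
The following hold for every $e$, uniformly in $e$.
\begin{enumerate}
\item One can compute a finite presentation of $B_e$ on the generators $\calx$.
\item $\bar B_e$ has solvable word problem, and $F(a,b)*S$ and $W$ are decidable in it.
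\item There is a computable non-decreasing function $\delta_e$ with the following property. Every element of $W$ of length at most $n$ in $\bar B_e$ has a reduced expression in the star $W$ whose central syllables are products of elements $\omega_{T,i}^{\pm1}$ with $T\le\delta_e(n)$.
\end{enumerate}
\end{thm}
\begin{proof}
(1): The construction presents $B_e$ by the $r_T$, the relators of the five copies of $K$, and finitely many relations identifying the generators of the $L_d$ and of $W$. We claim that the $r_T$ are redundant. By the relations of $K_d$, each word $\omega_{T,i}$ in $L_d$ equals its copy in $E_d$. The product of these copies over $i$ is trivial in $W$, hence in $K_0$. So $\sigma_{T,0}r_T\sigma_{T,0}^{-1}=\omega_{T,1}\cdots\omega_{T,m}=1$ follows from the other relations. Finally, $D$ and $S$ lie in the groups $K_d$, so $\calx$ generates.

(2): For $\Gamma=F(a,b)$ we can compute reduced expressions in $\Gamma'$. By (S2), $\Delta$ is decidable in $\Gamma'$. By (S2) and Lemma \ref{lem Y}(3), $W$ is decidable in $\Delta$. So we can also compute reduced expressions in $\Gamma''$.

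(3): For each word of length at most $n$ which lies in $W$, compute a reduced expression and write its central syllables in the $\omega_{T,i}$. Let $\delta_e(n)$ be the largest $T$ used, or $0$ if none is used.
\end{proof}

\section{The self-embedding and the word problem}\label{sect self}

We now apply \S\ref{sect completion} to $C=B_e$, and study the case in which \S\ref{sect fp} leads back to $B_e$.

List $\calx\cup\{x_1,y_1,x_2,y_2\}$ as $g_1,\dots,g_q$, and put
\[
\hat g_j=u_j(a',b')^{100}\,u_j(a,b)^{-100}.
\]
Let $\varphi$ be the substitution which replaces $g_j\in\calx$ by $\hat g_j$, rewritten as a word in the generators $\calx$ of $B_e$. Let $t_n$ be the word $\varphi^n(t)$.

A \emph{completion item} is a tuple $(v,n,\nu,\beta)$, where $v$ is a word in $\calx^{\pm1}$ and $\nu\in\{1,2\}$. If it enters $\Omega_e$ at stage $s$, put $v_s=v$ and $n(s)=n$. Place $s$ in $\Sigma'$ if $\nu=1$, and in $\Sigma''$ if $\nu=2$. Let $R_e$ be obtained by substituting $\hat g_j$ for $g_j$ in the finitely many relators of $B_e$ and in the words
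\[
t_{n(s)}\,u_s(x_1,y_1)\,v_s^{-1}\,u_s(x_i,y_i)^{-1}\qquad(s\in\Sigma),
\]
where $i=2$ for $s\in\Sigma'$ and $i=1$ for $s\in\Sigma''$. The set $R_e$ can be enumerated uniformly in $e$.

\begin{hypothesis}\label{hyp}
\begin{itemize}
\item[(a)] Each completion item $(v,n,\nu,\beta)\in\Omega_e$ has $\beta\ge|v|+|t_n|$. If $\nu=2$, then either $v$ is conjugate to $t_n$ in $B_e$, or $n=0$ and $v$ is conjugate to an involution in one of the five copies of $K$.
\item[(b)] The relator items in $\Omega_e$ are exactly the pairs $(r,\delta_e(|r|))$ with $r\in R_e$.
\end{itemize}
\end{hypothesis}

Assume this hypothesis for the rest of the section, and write $B=B_e$. Let $C_0=C$ be a copy of $B$. By (a), $v_s$ and $t_{n(s)}$ have the same order for $s\in\Sigma''$, so the groups $C_1$ and $C_2$ are defined. Put $C_3=C_2*F(a,b)$. Let $C_4$ be the amalgam of $C_3$ with $F(a',b')$ given by
\[
g_j\,u_j(a,b)^{100}=u_j(a',b')^{100}\qquad(1\le j\le q).
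\]
Eliminating the $g_j$ gives $C_4=\lan D\mid R_e\ran$, which is $\Gamma_e$ by (b). With $C_5=\Gamma_e*S$, $C_6=\Gamma_e'$ and $C_7=\Gamma_e''$, we obtain a chain
\begin{equation}\label{eq chain}
B\cong C_0\le C_1\le C_2\le C_3\le C_4\le C_5\le C_6\le C_7=B.
\end{equation}
The composite embedding is given by $\varphi$. Thus $\varphi$ is an injective endomorphism with image $C_0$, and the $t_n$ are involutions.

For $i\ge2$, the group $C_i$ is a star with center $C_{i-1}$. For $i=2$, the map $\pi$ is injective on the edge groups. For $i\ge3$, the map $\rho$ is injective on the edge groups. In all cases the images of the edge groups are decidable. Note also that $\rho(C_2)=1$.

\begin{thm}\label{thm self}
\begin{enumerate}
\item The word problem of $B$ is solved by a procedure which can be written down from $e$, and which declares a word trivial only after deriving it from the relators of $B_e$.
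\item Every involution of $B$ is conjugate to $\varphi^j(w)$ for some $j\ge0$ and some involution $w$ in a copy of $K$.
\item If $g\in C_2$ has length at most $n$ in $B$, where $n\ge1$, then $g$ has a reduced expression in $C_2$ whose central syllables have reduced expressions in $C_1$ all of whose residues are words of length less than $n$.
\end{enumerate}
\end{thm}

In (3), residues are read as words in the generators $\calx$ of the copy $C_0$.

To an expression $z_0m_1\cdots m_kz_k$ in one of the stars $C_2,\dots,C_7$ we attach \emph{test elements}. Suppose that $m_j$ and $m_{j+1}$ lie in the same leaf, with edge group $L$, and that $\rho(z_j)=\rho(l)$ for some $l\in L$. Then $l$ is unique, and $z_jl^{-1}$ is a test element. In $C_2$ we use $\pi$ in place of $\rho$. In $C_1$, a subword $\theta c\theta^{-1}$ contributes the test element $c$, and also $c\theta^+$ if the index of $\theta$ is in $\Sigma''$. Test elements are computable, and an expression is reduced exactly when all of them are non-trivial.

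Define a size $|g|_i$ for $g\in C_i$ as follows.
\begin{itemize}
\item $|g|_0$ and $|g|_7$ are the word lengths in $\calx$, and $|g|_2$ is the word length in $g_1,\dots,g_q$.
\item $|g|_1$ is the least weight of a word for $g$, where letters of $\calx$ have weight $1$ and $f_s$ has weight $s$.
\item For $i=3,5$, $|g|_i$ is the largest size of a $C_{i-1}$-syllable of $g$, or $0$ if there is none.
\item $|g|_4$ is the least number of powers of elements of $D$ with product $g$.
\item $|g|_6$ is the minimum of $1+\max_j|z_j|_5$ over the reduced expressions of $g$.
\end{itemize}
All these sizes are invariant under inversion and subadditive. Only $i=6$ needs comment. Reducing a product of two reduced expressions creates at most one new central syllable. It has the form $zlz'$, where $z$ and $z'$ are central syllables of the two factors and $l$ lies in some $L_d$. Since $|l|_5\le1$, subadditivity follows.

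\begin{prop}\label{prop descent}
Let $(\kappa_1,\dots,\kappa_7)=(1,6,1,\frac1{25},1,1,4)$. Let $1\le i\le7$ and $g\in C_i$ with $|g|_i\le n$. Then $g$ has a reduced expression over $C_{i-1}$ whose central syllables and test elements have size at most $\kappa_in$. If $g$ is an involution which is not conjugate into a leaf, then it is conjugate to an element of $C_{i-1}$ of size at most $\kappa_in$. (For $i=7$ we assume $n\ge1$.)
\end{prop}
\begin{proof}
{\bf Case $i=1$.} By Hypothesis \ref{hyp}(a), the words $v_s$ and $t_{n(s)}$ have length less than $s$. So removing a pinch lowers the weight, and a word of least weight is reduced. Its central syllables, test elements and residues have length at most its weight. For an involution, a word of least weight in the conjugacy class is cyclically reduced, so it has no stable letter.
\smallskip

\noindent
{\bf Cases $i=3,5$.} These are free products. The test elements are central syllables, and an involution is conjugate to its middle syllable.
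\smallskip

\noindent
{\bf Case $i=6$.} Take an expression realizing $|g|_6$. The test elements have the form $z_jl$ with $l$ in some $L_d$, and $|l|_5\le1$. Cyclic reduction conjugates an involution into a leaf or to an element of the same form.
\smallskip

In the remaining cases we apply Lemma \ref{lem cut} to a word realizing $|g|_i$. It suffices to prove the following. If $z$ is the value of a central word with at most $n$ letters, and $l$ is an element of an edge group with the same image as $z$ under $\pi$ or $\rho$, then both $z$ and $l$ have size at most $\kappa_in/2$. Our bounds for $z$ hold whether or not such an $l$ exists.
\smallskip

\noindent
{\bf Case $i=2$.} Both $f_s$ and $f_s'$ have size at most $3s$. By Lemma \ref{lem words}(1), every element $l$ of an edge group satisfies $|l|_1\le3|\pi(l)|$. Since $\pi$ does not increase length, $z$ and $l$ have size at most $3n$.
\smallskip

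\noindent
{\bf Case $i=4$.} The letters from the center are powers of $a$ and $b$, and have size $0$. Elements of the edge group have size at most $2$, since their $C_2$-syllables have the form $g_j^{\pm1}$ or $g_j^{-1}g_{j'}$. By Lemma \ref{lem words}(1), the image under $\rho$ of a non-trivial element of the edge group has at least $100$ syllables. A word with this image has at least $100$ letters. So $z$ and $l$ have size at most $2n/100$.
\smallskip

\noindent
{\bf Case $i=7$.} We claim that $|l|_6\le1+|\rho(l)|$ for $l\in W$, where $|\rho(l)|$ is the length in $\bar B_e$. Take the expression for $l$ given by Theorem \ref{thm fp}(3). By Hypothesis \ref{hyp}(b), each $T$ used in it satisfies
\[
\delta_e(|r_T|)<T\le\delta_e(|\rho(l)|).
\]
So $|r_T|<|\rho(l)|$. By Lemma \ref{lem Y}(2), the central syllables have size at most $|\rho(l)|$ in $C_5$. Now merge each run of syllables from the same $E_d$ which are separated by central syllables lying in $L_d$. These central syllables are not in $Y_d$, so each run has its value in $J_d\sminus L_d$. The result is a reduced expression in $C_6$, and the claim follows.

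Letters from the groups $K_d$ have size at most $2$ in $C_6$. Hence each piece of a central word has size at most twice its length. So $|z|_6\le2n$ and $|l|_6\le n+1\le2n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm self}]
We use that $\kappa_1\cdots\kappa_7=24/25<1$.

(1): Let $\caln\subseteq B$ be the smallest set such that
\begin{itemize}
\item $\varphi(\caln)\subseteq\caln$, and
\item $\caln$ contains the value of every expression with $k\ge1$, in one of $C_1,\dots,C_7$, all of whose test elements lie in $\caln$.
\end{itemize}
Recall that in a star we require the $m_j$ to lie outside the edge groups, which is a decidable condition. As $B$ is finitely presented, the words representing elements of $\caln$ can be enumerated, by a procedure depending computably on $e$. The normal form theorems and the injectivity of $\varphi$ show that $1\notin\caln$.

Suppose that $g\ne1$ lies outside $\caln$ and has least length $n$ among such elements. Take the expression from Proposition \ref{prop descent} with $i=7$. Either $k=0$, or some test element lies outside $\caln$. In both cases $C_6$ has a non-trivial element outside $\caln$ of size at most $\kappa_7n$. Continuing down \eqref{eq chain}, we reach an element $\varphi(c)\notin\caln$ with $c\ne1$ and $|c|\le24n/25$. Then $c\notin\caln$, a contradiction.

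So $\caln=B\sminus\{1\}$. The required procedure enumerates the trivial words and the words for $\caln$ in parallel.

(2): The leaves in \eqref{eq chain} are free groups or copies of $K$. By Proposition \ref{prop descent}, an involution of length $n$ is conjugate into a copy of $K$, or to $\varphi(c)$ with $|c|<n$. Now use induction on $n$.

(3): For $i\ge3$, the only reduced expression of $g$ in $C_i$ is $g$ itself. So $|g|_2\le4n/25$. Apply the cases $i=2$ and $i=1$ of Proposition \ref{prop descent}, together with the bound on residues in the proof of the latter.
\end{proof}

\section{The proof of Theorem \ref{thm main}}\label{sect main}

We first show how to compute with double cosets, and then choose $e$. Until that choice is made, we continue to assume Hypothesis \ref{hyp}. Define subgroups of $B$ by
\[
A_0=1,\qquad A_{m+1}=\lan\varphi(A_m),F_1,F_2\ran,\qquad A=\bigcup_mA_m .
\]
If we take $H=A_m$ in the copy $C_0$ of $B$, then the group $H_2$ of \S\ref{sect completion} is $A_{m+1}$. If we take $H=A$, then $H_2=A$. Call $g\in B$ \emph{new} if $g\notin A\varphi(B)A$. Elements outside $C_2$ are new. In particular, so are the non-trivial elements of the copies of $K$.

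\begin{lemma}\label{lem outer}
For $g\in B\sminus C_2$ and $g'\in B$ there is at most one $c\in C_2$ with $cg\in g'C_2$, and the only possible candidate can be computed. In particular $C_2$ is malnormal in $B$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm self}(1), we can compute reduced expressions at every step of \eqref{eq chain}. Let $g\in C_i\sminus C_{i-1}$. If $c$ exists, then also $g'\in C_i\sminus C_{i-1}$, and (S1) gives $cz_0=z_0'l$ with $l$ in a known edge group. Since $\rho(c)=1$, we know $\rho(l)$. This determines $l$, and hence $c$.
\end{proof}

Consider the following recursive procedure $\mathsf M$, applied to a word $g$ of length $n$. Accept if $g=1$, and reject if $g\notin C_2$. Otherwise search for expressions as in Theorem \ref{thm self}(3). Accept if, for each central syllable, there is a choice of frames such that $\mathsf M$ accepts all the residues. Reject otherwise. The procedure halts because residues are shorter than $g$, and it accepts only elements of $A$.

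\begin{prop}\label{prop decide}
Suppose that $\mathsf M$ rejects every word $v_s$. Then:
\begin{enumerate}
\item $\mathsf M$ decides membership in $A$, and $A$ contains none of the $t_n,v_s$.
\item One can decide whether an element is new, and whether two new elements lie in the same double coset of $A$. The procedures depend computably on $e$.
\item Every $g\in B\sminus A$ lies in $A\varphi^j(g')A$ for some $j\ge0$ and some new $g'$.
\end{enumerate}
\end{prop}
\begin{proof}
(1): We show by induction on $m$ that $\mathsf M$ accepts all words for elements of $A_m$, and that no $t_n$ lies in $A_m$. This is clear for $m=0$. If it holds for $m$, then no $v_s$ lies in $A_m$, so \S\ref{sect completion} applies with $H=A_m$. By (S2) and Lemma \ref{lem fold}, $\mathsf M$ accepts the elements of $A_{m+1}$. Also $A_{m+1}\cap\varphi(B)=\varphi(A_m)$, so $t_n\notin A_{m+1}$ for $n\ge1$. Finally $t_0\notin C_2$.

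(2): By (1), \S\ref{sect completion} applies with $H=A$. Membership in $H$, $H_1$ and $H_2$ is decidable by Theorem \ref{thm completion}(1), so trimming is effective. Thus, within its double coset, we can replace $g\notin A$ by an element of one of four kinds:
\begin{itemize}
\item an element outside $C_2$;
\item a $2$-trim element with $k\ge1$;
\item a $1$-trim element;
\item an element of $C_0$.
\end{itemize}
By Lemma \ref{lem trim}, the kind depends only on the double coset. The new elements are those of the first three kinds.

Let $g,g'$ be of the same one of these three kinds. Lemmas \ref{lem outer}, \ref{lem trim} and \ref{lem words}(2) give a computable finite set containing every $\alpha\in A$ with $\alpha g\in g'A$. For each $\alpha$ in this set, test whether $\alpha$ and $g'^{-1}\alpha g$ lie in $A$.

(3): If $g\notin A$ is not new, trim the expressions of Theorem \ref{thm self}(3). The process ends with a residue, so $g\in A\varphi(c)A$ with $c\notin A$ shorter than $g$. Now use induction on length.
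\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
{\bf The choice of $e$.} The procedures above can be written down for any $e$, although for a general $e$ they may fail to halt or give wrong answers. For arbitrary $e$, let $\Pi(e)$ be the set of items produced by the following two processes, run independently.

The first process enumerates $R_e$ and outputs $(r,\delta_e(|r|))$ for each $r\in R_e$. By Theorem \ref{thm fp}(3) it does so for every $e$.

The second process runs through all pairs $(v,P)$. Here $v$ is a word, and $P$ is either empty or a pair $(g,w)$, where $g$ is a word and $w$ is one of the $t_n$ or an involution in a copy of $K$. The pair $(v,P)$ is skipped unless $\mathsf M$ rejects $v$, and the procedures report that $v$ is new, that $v\notin AtA$, and that $v\notin A\tilde v^{\pm1}A$ for each word $\tilde v$ output earlier by this process. If the pair is not skipped, the process acts as follows.
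\begin{itemize}
\item If $P$ is empty and the procedures report $v^{-1}\notin AvA$, it outputs $(v,0,1,|v|+|t_0|)$.
\item If $P=(g,w)$ and the word problem procedure reports $v=gwg^{-1}$, it outputs $(v,n,2,|v|+|t_n|)$. Here $w=t_n$, or else $w$ is in a copy of $K$ and $n=0$.
\end{itemize}

The set $\Pi(e)$ is recursively enumerable uniformly in $e$. By Kleene's recursion theorem there is an $e$ with $\Omega_e=\Pi(e)$. Fix such an $e$.

Reported equalities are always true in $B_e$. So Hypothesis \ref{hyp} holds, whatever the other reports may be, and the results of \S\ref{sect self} apply. By construction $\mathsf M$ rejects every $v_s$, so Proposition \ref{prop decide} applies as well. Hence all the procedures halt and are correct for this $e$. In particular the elements
\begin{equation}\label{eq distinct}
t,\qquad v_s\ \ (s\in\Sigma),\qquad v_s^{-1}\ \ (s\in\Sigma')
\end{equation}
are new and lie in pairwise distinct double cosets of $A$. The group $B=B_e$ is finitely presented and contains $K$, so it contains $Q$ and an infinite dihedral group.
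\smallskip

\noindent
{\bf Part (a).} Apply Theorem \ref{thm completion}(1) with $H=A_m$ and with $H=A$. It gives $A_1=F_1*F_2$, $A_{m+1}=A_1*\varphi(A_m)$ and $A\cap\varphi(B)=\varphi(A)$.
\smallskip

\noindent
{\bf Part (b).} We show by induction that $A_m$ is malnormal in $B$ and that the double cosets $A_mt_nA_m$ are distinct. For $m=0$ this holds because $\varphi$ is injective and $t\notin\varphi(B)$. Assume it for $m$. The $t_n$ with $n\ge1$ are not new, so by \eqref{eq distinct} the free group $H=A_m$ satisfies the assumptions of Theorem \ref{thm completion}(2). Hence $A_{m+1}$ is malnormal in $C_2$, and the $t_n$ with $n\ge1$ lie in distinct double cosets of $A_{m+1}$. Since $C_2$ is malnormal in $B$ and $t_0\notin C_2$, the induction is complete. Both properties pass to the union $A$, and $t_n\notin A$ by Proposition \ref{prop decide}(1).
\smallskip

\noindent
{\bf Part (c).} As $A$ is malnormal, a double coset $AgA\ne A$ which equals its inverse contains an involution \cite[Lemma 2.1]{RST}. Any two involutions in it are conjugate. Indeed, after conjugating one of them by an element of $A$, both interchange the same two cosets, and so they are equal.

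Let $w$ be an involution in a copy of $K$. It is new. By the definition of the second process, $AwA$ contains $t$ or some $v_s$ with $s\in\Sigma''$. So $w$ is conjugate to $t$ or to $v_s$, and $\varphi(w)$ is conjugate to $t_1$ or to $t_{n(s)+1}$. By Theorem \ref{thm self}(2), every involution of $B$ is therefore conjugate to some $t_n$ or into a copy of $K$.

It follows that the second process misses nothing: every new $g$ lies in $AtA$ or in some $Av_s^{\pm1}A$. By Theorem \ref{thm completion}(1), $\varphi(g)$ then lies in $At_1A$ or in $At_{n(s)+1}A$. For arbitrary $g\in B\sminus A$, apply Proposition \ref{prop decide}(3) and use $\varphi(A)\le A$.
\end{proof}

\section{The proof of Theorem \ref{thm s2t}}

Let $B,\varphi,t,A$ be as in Theorem \ref{thm main}, and put
\[
\calg=\lan B,z\mid zgz^{-1}=\varphi(g)\ \ (g\in B)\ran,\qquad\cala=\lan A,z\ran .
\]
It suffices to impose the new relations on generators of $B$, so $\calg$ is finitely presented. It contains $B$, and hence $Q$. We have
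\[
\calg=B_\infty\rtimes\lan z\ran,\qquad\cala=A_\infty\rtimes\lan z\ran,
\]
where $B_\infty=\bigcup_jz^{-j}Bz^j$ and $A_\infty=\bigcup_jz^{-j}Az^j$. By Theorem \ref{thm main}(a), $A_\infty$ is the free product of the groups $z^jA_1z^{-j}$, $j\in\mathbb Z$. So $\cala=A_1*\lan z\ran$ is free of rank $5$. This proves (1) and (3). Also $\cala\cap B=A$, because $\varphi^{-1}(A)=A$. Thus $t\notin\cala$.

Every double coset of $\cala$ meets $B$. As $t_n=z^ntz^{-n}$, Theorem \ref{thm main}(c) gives $\calg=\cala\cup\cala t\cala$. So the action on the cosets of $\cala$ is $2$-transitive.

To see that it is sharp, let $\alpha\in\cala\cap t\cala t$. Replacing $\alpha$ by its inverse if necessary, we can write $\alpha=\alpha_1z^k$ and $t\alpha t=\alpha_2z^k$ with $k\ge0$ and $\alpha_1,\alpha_2\in A_\infty$. Then
\[
t\,\alpha_1\,t_k=\alpha_2 .
\]
Conjugate this equation by a power $z^j$ which carries $\alpha_1$ and $\alpha_2$ into $A$. We get $t_{k+j}\in At_jA$, so $k=0$ by Theorem \ref{thm main}(b). Malnormality of $A$ now gives $\alpha_1=1$. This proves (2).

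Finally, suppose that $V\ne1$ is an abelian normal subgroup of $\calg$. It is transitive, hence regular, so $\calg/V\cong\cala$ is torsion-free. Then all involutions lie in $V$ and commute. This is impossible, since $B$ contains an infinite dihedral group. This proves (4). \qed

\appendix
\section{Background on the Boone--Higman conjecture}\label{app}

Boone and Higman \cite{BH} proved that a finitely generated group has solvable word problem exactly when it embeds in a simple subgroup of a finitely presented group. Their conjecture asks for the simple group itself to be finitely presented. Its history is surveyed in \cite{BBMZ1}. It was proved for hyperbolic groups in \cite{BBMZ2}, and for automorphism groups of free groups in \cite{BFHZ}.

Both proofs pass through permutation groups. An action of a group $G$ on a countable set is of \emph{type \textup{(A)}} if it is faithful, $G$ is finitely presented, all point stabilizers are finitely generated, and there are finitely many orbits on two-element subsets.

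\begin{thm}[Belk--Zaremsky \cite{BZ}, Zaremsky \cite{Za}]
If $G$ has an action of type \textup{(A)}, then the associated twisted Brin--Thompson group is a finitely presented simple group containing $G$.
\end{thm}

The statement that every finitely generated group with solvable word problem embeds in a group with an action of type (A) is known as the permutational Boone--Higman conjecture. The actions in Theorem \ref{thm s2t} are of type (A), which proves this statement and Corollary \ref{cor BH}. They meet the condition on pairs in the strongest possible way: there is a single orbit on ordered pairs of distinct points, and the group acts freely on it.

\end{document}
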